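\documentclass{article}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{slashed}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Dirac}{\slashed{D}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\osc}{osc}

\title{The Higson corona and a uniformly contractible manifold that is not hyperspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

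\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 5$ we construct a complete, uniformly contractible Riemannian metric on $\bR^n$ for which every compactly supported map to $S^n$ with small Lipschitz constant has degree zero. This answers Gromov's question on the hypersphericity of uniformly contractible manifolds in the negative, also in its rational form. The same metric disproves Weinberger's conjecture on the cohomology of the Higson corona, when no bounded geometry is assumed. Its Dirac operator is not Fredholm, but every index pairing of the resulting obstruction on the Higson corona vanishes. The proof makes the fundamental class summable at unit scale, using the vanishing of bounded cohomology of simply connected spaces at infinitely many scales.

\medskip\noindent
\textbf{MSC Classification:} Global geometric and topological methods [53C23], Index theory [19K56], Coarse geometry [51F30], Exotic index theories [58J22].
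\end{abstract}

\tableofcontents

\section{Introduction}

The Dirac operator $\Dirac$ of a complete spin manifold $M$ is Fredholm when the scalar curvature is uniformly positive outside a compact set. Fries \cite{Fries} showed that Fredholmness is equivalent to invertibility at infinity, which is the hypothesis behind the relative index theorems of Gromov--Lawson \cite{GL} and Bunke \cite{Bunke}. It is therefore a basic problem to recognize from the large scale geometry of $M$ that $\Dirac$ cannot be Fredholm.

There are two classical tools for this. The first is to twist $\Dirac$ by a bundle pulled back along a very contracting map to a sphere and apply the relative index theorem. An $n$-manifold $M$ is called \emph{hyperspherical} if for every $\epsilon>0$ there is an $\epsilon$-Lipschitz map $M\to S^n$ of non-zero degree which is constant outside a compact set. This holds in particular if $M$ is \emph{rationally hypereuclidean}, meaning that there is a proper Lipschitz map $M\to\bR^n$ of non-zero degree. The second tool, due to Higson and Roe \cite{Roe93}, is the Higson corona $\nu M$. As explained in \cite[Section 5]{Fries}, a Fredholm Dirac operator defines a truly unbounded Kasparov module over the Higson compactification. The class $\partial[\Dirac]\in K_{n-1}(\nu M)$ is thus an obstruction to Fredholmness, and one detects it by pairing with the $K$-theory of $\nu M$.

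Both tools were expected to apply to every \emph{uniformly contractible} manifold. This means that for every $R$ there is an $S$ such that each ball of radius $R$ is null-homotopic in the concentric ball of radius $S$. Gromov asked whether such manifolds are hyperspherical, or even rationally hypereuclidean \cite{Gromov86,Gromov93}. Weinberger's conjecture predicts that the boundary map $\check H^{n-1}(\nu M;\bQ)\to H^n_c(M;\bQ)$ is onto. See \cite{Roe93,DF,Dra00} for these problems and their relation to the Novikov conjecture.

The closest earlier work is by Dranishnikov--Ferry--Weinberger \cite{DFW}. For every $k$ they constructed a uniformly contractible metric on a Euclidean space which is not mod $k$ hypereuclidean. Their obstruction concerns torsion and does not exclude maps of non-zero degree. To our knowledge the rational problems have remained open. In this paper we show that both have a negative answer.

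\begin{theorem}\label{thm:main}
For every $n\geq5$ there is a complete, uniformly contractible Riemannian manifold $M$, diffeomorphic to $\bR^n$ and of finite asymptotic dimension, which is not hyperspherical. That is, there is an $\epsilon>0$ such that every $\epsilon$-Lipschitz map $M\to S^n$ which is constant outside a compact set has degree zero. In particular, every proper Lipschitz map $M\to\bR^n$ has degree zero.
\end{theorem}

The Higson corona does no better on this manifold.

\begin{theorem}\label{thm:corona}
The manifold $M$ in Theorem~\ref{thm:main} can be chosen such that the boundary maps
\[
\check H^{n-1}(\nu M;\bQ)\to H^n_c(M;\bQ)\cong\bQ
\quad\text{and}\quad
K^{n-1}(\nu M)\to K^n(M)\cong\bZ
\]
are zero. Consequently $\langle\partial[\Dirac],x\rangle=0$ for every $x\in K^{n-1}(\nu M)$. Nevertheless, $\Dirac$ is not Fredholm.
\end{theorem}

The last assertion comes from Yu's theorem on spaces of finite asymptotic dimension \cite{Yu}. Hence the coarse index of $M$ contains rational information which neither of the two classical tools can see.

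Our construction gives no bound on the local geometry of $M$. We make no claim about manifolds of bounded geometry, such as universal covers of closed aspherical manifolds. For positive results under that assumption, see \cite{Dra03}. The original motivation for Gromov's question was to exclude uniformly positive scalar curvature on uniformly contractible manifolds. A width estimate which implies this has recently been announced in \cite{OpenAI}. Theorem~\ref{thm:main} shows that this conclusion cannot be reached through hypersphericity.

Both theorems are deduced in Section~\ref{sec:consequences} from the following statement, which says that $M$ has finite simplicial volume when measured with simplices of unit size.

\begin{theorem}\label{thm:summable}
For every $n\geq5$ there are a complete, uniformly contractible Riemannian metric of finite asymptotic dimension on $M=\bR^n$ and a number $\mu<\infty$ with the following property. For every compact $A\subseteq M$, the fundamental class $[M]$ is represented by a locally finite real singular cycle $\sum a_\sigma\sigma$ such that
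\begin{enumerate}
\item $\sum|a_\sigma|\leq\mu$;
\item every simplex of the cycle which meets $A$ has diameter at most $1$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm:summable} is completed in Section~\ref{sec:metric}. Its idea is to treat one scale at a time, from coarse to fine. Given a fundamental cycle of small norm, we declare its singular simplices to be standard simplices of unit size and attach them to $M$ by a mapping cylinder. This complex is locally contractible and carries a cycle of small norm, but it is not a manifold. We then spread $M$ over the complex by a map whose fibres are approximately simply connected. Such fibres have no $\ell^1$-homology, so the cycle lifts back to $M$ with much smaller simplices. The norm grows only by a factor depending on $n$, and the process can be repeated.

Several ingredients are borrowed. The lifting of cycles is a controlled version of Gromov's mapping theorem in bounded cohomology \cite{Gromov82,Ivanov}. Maps with simply connected fibres onto complexes of higher dimension are classical in controlled topology, see \cite{BFM} and the references there, and their use to produce Riemannian metrics appears in \cite{FO,DFW}. We prove the versions that we need.

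The paper is organized as follows. Section~\ref{sec:examples} contains examples illustrating Theorem~\ref{thm:summable}. In Section~\ref{sec:lifting} we lift cycles along maps with approximately simply connected fibres. In Section~\ref{sec:step} we pass from one scale to the next. In Section~\ref{sec:metric} we assemble all scales into one metric, and in Section~\ref{sec:consequences} we turn to Lipschitz maps and index theory.

\section{Examples}\label{sec:examples}

The examples in this section are not used in the proofs.

\begin{example}
In flat $\bR^n$, the straight simplex spanned by a set of diameter at most $1$ has volume at most $1$. A fundamental cycle satisfying the second condition in Theorem~\ref{thm:summable} for a large ball $A$ therefore has norm at least comparable to the volume of $A$. The theorem asserts that uniform contractibility does not force any such growth.
\end{example}

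\begin{example}
For complexes the phenomenon is easy to produce. Glue $k$ copies of a triangulated mapping cylinder of a degree two self-map of $S^n$ end to end. The result is homotopy equivalent to $S^n$, and it is locally contractible with constants independent of $k$. The first sphere represents $2^k$ times the generator of $H_n$. So the generator has a representative of norm $O(2^{-k})$ with simplices of unit size. The difficulty in Theorem~\ref{thm:summable} is to obtain this effect for the fundamental class of a manifold, at all places and all scales.
\end{example}

\begin{example}
Let $M$ be as in Theorem~\ref{thm:summable} with $n$ even. Let $E$ be the range of a smooth projection $M\to M_k(\bC)$ which is constant outside a compact set. The relative index of \cite{GL} comparing $\Dirac_E$ with the untwisted operator is the integral of the top Chern character form of $E$. Lemma~\ref{lem:pairing} below, applied to Grassmannians, gives an $\epsilon_k>0$ such that this integral vanishes whenever the projection is $\epsilon_k$-Lipschitz.
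\end{example}

\section{Lifting cycles}\label{sec:lifting}

From now on $M=\bR^n$ with $n\geq5$, and $t(x)=|x|$ is the Euclidean norm, which serves as an exhaustion function. A constant is \emph{universal} if it depends only on $n$. Chains have real coefficients. A \emph{fundamental cycle} is a locally finite singular cycle representing $[M]$.

\subsection{Preliminaries for complexes and $\ell^1$-chains}

By a \emph{complex} we mean a connected, locally finite simplicial complex $K$ of dimension at most $n+1$. We give it the path metric $d$ induced by the distance $\frac12\sum_v|x_v-y_v|$ in barycentric coordinates. This metric is proper and geodesic, and simplices have diameter at most $1$. Balls are open.

\begin{lemma}\label{lem:complex}
Let $K$ be a complex.
\begin{enumerate}
\item For $r\leq1$, the ball $B(x,r)$ is null-homotopic in $B(x,2r)$.
\item Each ball of radius $1/(n+2)$ lies in the open star of a vertex.
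\item If a map $f$ from $K$ to a pseudometric space sends each simplex to a set of diameter at most $D$, then $f(x)$ and $f(y)$ are at distance at most $2D(d(x,y)+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in B(x,r)$ and $s=\frac12\sum|x_v-y_v|<1$. The point $m$ with coordinates $m_v=\min(x_v,y_v)/(1-s)$ depends continuously on $y$. It lies in the smallest simplex containing $x$ and in the smallest simplex containing $y$, and it is within distance $s$ of both points. Moving linearly from $y$ to $m$ and then to $x$ proves the first claim.

The second claim holds since some coordinate of the centre is at least $1/(n+2)$. For the third, cut a geodesic into at most $2d(x,y)+1$ pieces of length at most $\frac12$. The smallest simplices containing two consecutive division points intersect.
\end{proof}

An \emph{$\ell^1$-chain} is a formal sum $\gamma=\sum a_\sigma\sigma$ of singular simplices with $\norm\gamma=\sum|a_\sigma|<\infty$. A cycle of degree zero is always required to have coefficient sum zero. We use two known results. The real bounded cohomology of a simply connected countable CW complex vanishes in positive degrees \cite{Gromov82,Ivanov}. If the bounded cohomology of a space vanishes in all positive degrees, then every $\ell^1$-cycle of positive degree bounds an $\ell^1$-chain \cite{MM}.

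\begin{lemma}\label{lem:ubc}
There is a universal $C_0\geq1$ such that, in any simply connected manifold, every $\ell^1$-cycle $z$ of degree at most $n$ bounds an $\ell^1$-chain of norm at most $C_0\norm z$.
\end{lemma}

\begin{proof}
In degree zero this follows from path connectedness. In a positive degree, the results above and the open mapping theorem give such a constant for each simply connected countable CW complex. If the best constants of a sequence of manifolds were unbounded, there would be no constant for their wedge, since the wedge retracts onto each of them.
\end{proof}

A formal sum of singular simplices in $M$ is \emph{locally summable} if, for every compact set, the simplices meeting it have summable coefficients. For a simplex $\sigma$ let $t(\sigma)$ be the maximum of $t$ on $\sigma$. For $W>1$ put
\[
\norm\gamma_W=\sum|a_\sigma|\,W^{t(\sigma)}\in[0,\infty].
\]
Then $\norm{\partial\gamma}_W\leq(n+2)\norm\gamma_W$ in degrees at most $n+1$.

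\subsection{Maps with approximately simply connected fibres}

\begin{definition}\label{def:uv}
A proper map $p\colon M\to K$ to a complex is $UV^1(\eta)$ if the following holds for $i=0,1,2$. Whenever $\alpha_0\colon\partial D^i\to M$ is a map and $\alpha\colon D^i\to K$ extends $p\alpha_0$, there is an extension $\tilde\alpha\colon D^i\to M$ of $\alpha_0$ such that $p\tilde\alpha(D^i)$ lies in the open $\eta$-neighbourhood of $\alpha(D^i)$.
\end{definition}

For $i=0$ this says that the image of $p$ is $\eta$-dense. We write
\[
d_p(x,y)=d(p(x),p(y)),\qquad V_p(u,r)=p^{-1}B(u,r)
\]
for $x,y\in M$ and $u\in K$.

\begin{lemma}\label{lem:fill}
Let $p$ be $UV^1(\eta)$ and $\eta\leq r\leq\frac12$. Every $\ell^1$-cycle $z$ of degree at most $n$ in $V_p(u,r)$ bounds an $\ell^1$-chain in $V_p(u,5r)$ of norm at most $C_0\norm z$.
\end{lemma}

\begin{proof}
By the case $i=1$ of the definition, $V_p(u,r)$ lies in a single component $X$ of $V_p(u,2r)$. By Lemma~\ref{lem:complex} and the case $i=2$, every loop in $X$ contracts in $V_p(u,5r)$. The inclusion of $X$ therefore lifts to the universal cover of a component of $V_p(u,5r)$. Fill the lifted cycle by Lemma~\ref{lem:ubc} and project.
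\end{proof}

Let $C_*$ be the chain complex of a simplicial or semi-simplicial complex of dimension at most $n+1$, with the simplices as basis. An \emph{$r$-marking} is a choice of points $u_\sigma\in K$ such that $d(u_\sigma,u_\tau)\leq r$ whenever $\tau$ is a codimension one face of $\sigma$. All chain maps preserve augmentations.

\begin{lemma}\label{lem:carrier}
There is a universal $C_1\geq3$ such that the following holds when $p$ is $UV^1(\eta)$, $\eta\leq r\leq1/C_1$ and $C_*$ has an $r$-marking.
\begin{enumerate}
\item There is a chain map $\Lambda$ from $C_*$ to the $\ell^1$-chains of $M$ such that $\Lambda\sigma$ lies in $V_p(u_\sigma,C_1r)$ and $\norm{\Lambda\sigma}\leq C_1$.
\item Suppose that $C_{n+1}=0$. Let $\Phi,\Psi$ be chain maps such that $\Phi\sigma$ and $\Psi\sigma$ lie in $V_p(u_\sigma,r)$ and have norm at most $a$. Then $\Phi-\Psi=\partial H+H\partial$, where $H\sigma$ is an $\ell^1$-chain in $V_p(u_\sigma,C_1r)$ with $\norm{H\sigma}\leq C_1a$.
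\end{enumerate}
\end{lemma}

\begin{proof}
For a vertex $\sigma$ let $\Lambda\sigma$ be a point of $V_p(u_\sigma,r)$. In higher degrees, fill the cycle $\Lambda\partial\sigma$ by Lemma~\ref{lem:fill}. Similarly, let $H\sigma$ be a filling of $\Phi\sigma-\Psi\sigma-H\partial\sigma$. In both constructions the radii satisfy $r_0\leq5r$ and $r_{k+1}\leq5(r_k+r)$. In each degree the norm bound is at most $C_0(n+2)$ times the previous one, plus $2C_0a$ in the case of $H$. There are at most $n+2$ degrees, so a universal $C_1$ bounds everything.
\end{proof}

We now fix the universal constants
\begin{equation}\label{eq:constants}
\delta=\frac1{300(n+2)C_1},\qquad \eta=\frac{\delta}{2C_1^2},\qquad\theta=14\delta .
\end{equation}
Note that $3\theta<1/(n+2)$. A chain is \emph{$p$-small} if all of its simplices have $d_p$-diameter at most $\delta$.

\begin{proposition}\label{prop:lift}
There is a universal $C_2$ with the following property. Let $p\colon M\to K$ be $UV^1(\eta)$. Then there is a chain map $E$ from the simplicial chains of $K$ to the $p$-small $\ell^1$-chains of $M$ such that:
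\begin{enumerate}
\item for each simplex $\tau$, we have $\norm{E\tau}\leq C_2$, and $E\tau$ lies in the preimage of the $\delta$-neighbourhood of $\tau$;
\item if $z$ is a locally finite simplicial cycle representing $p_*[M]$, $W>1$ and $\epsilon>0$, then there is a $p$-small fundamental cycle
\[
c=Ez+\partial\beta,
\]
where $\beta$ is locally summable and $p$-small, and $\norm\beta_W<\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a universal $m$ such that the $m$-th barycentric subdivision $K^{[m]}$ has mesh at most $\eta$. Mark each of its simplices by its barycentre, and let $\Lambda$ be given by Lemma~\ref{lem:carrier} with $r=\eta$. The map $E=\Lambda\circ\sd^m$ satisfies the first claim.

Choose a triangulation of $M$ so fine that $p$ has a simplicial approximation $\bar p$ with values in $K^{[m]}$. Order its vertices, so that simplicial chains become singular chains, and let $c_*$ be its fundamental cycle. Mark a simplex $\sigma$ by the barycentre $u_\sigma$ of $\bar p(\sigma)$. Both $\sigma$ and $\Lambda\bar p_\#\sigma$ lie in $V_p(u_\sigma,C_1\eta)$. By Lemma~\ref{lem:carrier},
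\[
\Lambda\bar p_\#c_*-c_*=\partial Hc_*,
\]
with $H\sigma$ in $V_p(u_\sigma,C_1^2\eta)=V_p(u_\sigma,\delta/2)$.

The map $\bar p$ is properly homotopic to $p$. Hence $\bar p_\#c_*-\sd^mz=\partial y$ for a locally finite simplicial chain $y$, and
\[
Ez=c_*+\partial(Hc_*-\Lambda y).
\]
Since $p$ is proper, $Hc_*-\Lambda y$ is a locally finite sum $\sum_i\beta_i$ of $p$-small $\ell^1$-chains, each lying in a compact set. Truncate $\beta_i$ to a finite chain $\beta_i'$ such that $\sum_i\norm{\beta_i'-\beta_i}_W<\epsilon$. Then $c=c_*+\partial\sum_i\beta_i'$ and $\beta=\sum_i(\beta_i'-\beta_i)$ are as required.
\end{proof}

It is essential that the last truncation can be made arbitrarily accurate. The homology $y$ is completely uncontrolled, and it only affects the number of simplices of $c$.

\section{Passing to a finer scale}\label{sec:step}

We call $p\colon M\to K$ \emph{admissible} if it is $UV^1(\eta)$ and $d_p(x,y)\leq1$ implies $|t(x)-t(y)|\leq1$. The purpose of this section is to prove the following proposition.

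\begin{proposition}\label{prop:step}
There is a universal $C_3\geq1$ with the following property. Let $W>1$, let $p\colon M\to K$ be admissible, and let $c$ be a $p$-small fundamental cycle with $\norm c_W<\infty$. Then there are an admissible map $p'\colon M\to K'$ and a $p'$-small fundamental cycle $c'$ such that:
\begin{enumerate}
\item $d_p\leq\theta(d_{p'}+1)$ and $d_{p'}\leq C_3(d_p+1)$;
\item every subset of $M$ of $d_{p'}$-diameter at most $\frac12$ is null-homotopic in its $d_p$-neighbourhood of radius $1$;
\item $c-c'=\partial b$, where $b$ is locally summable, its simplices have $d_p$-diameter at most $1$, and
\[
\norm{c'}_W+\norm b_W\leq C_3W\norm c_W .
\]
\end{enumerate}
\end{proposition}

We use general position and the triangulation of proper piecewise linear maps as in \cite{Hudson}. Since $M$ is not compact, approximations and subdivisions are always allowed to become finer towards infinity.

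\subsection{The mapping cylinder}

Let $Z$ be the disjoint union of the following three locally finite simplicial complexes, each of which comes with a proper map to $M$.
\begin{itemize}
\item $Z_1$ is the realization of the semi-simplicial set formed by the simplices of $c$ and their iterated faces. It is triangulated by its second barycentric subdivision and mapped tautologically.
\item $Z_2$ is $M$ itself, mapped by the identity, with a piecewise linear triangulation whose simplices have $d_p$-diameter at most $\delta$.
\item $Z_3$ consists of one interval for each pair of vertices $v\neq v'$ of $Z_2$ with $d_p(v,v')\leq3\delta$. The interval is mapped to a path from $v$ to $v'$ of $d_p$-diameter at most $4\delta$. Such a path exists since $p$ is $UV^1(\eta)$.
\end{itemize}
As $\dim Z=n$, we can approximate the resulting map by a non-degenerate proper piecewise linear map $e\colon Z\to M$. We keep it fixed on $Z_2$ and on the endpoints of the intervals. We choose $e$ properly homotopic to the original map and within $d_p$-distance $\delta$ of it. Each simplex of $Z$ then has an image of $d_p$-diameter at most $6\delta$.

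Let $K'$ be the mapping cylinder of $e$, in which $(z,1)\in Z\times[0,1]$ is identified with $e(z)\in M$. Let $\pi\colon K'\to M$ be the canonical retraction. It is a proper homotopy equivalence.

To triangulate $K'$, choose subdivisions $\hat Z$ of $Z$ and $\hat M$ of the triangulation $Z_2$ of $M$ for which $e$ is simplicial. Then $e$ is injective on each simplex of $\hat Z$. Consider the cells
\[
\sigma\times\{0\},\quad\sigma\times[0,\tfrac12]\quad(\sigma\in Z),\qquad
\hat\sigma\times\{\tfrac12\},\quad\hat\sigma\times[\tfrac12,1]\quad(\hat\sigma\in\hat Z),
\]
together with the simplices of $\hat M$. They form a locally finite regular cell complex. We triangulate $K'$ by its barycentric subdivision, which makes $K'$ a complex in the sense of Section~\ref{sec:lifting}. On $Z\times\{0\}$ this is the barycentric subdivision of $Z$, however fine $\hat Z$ may be.

Every closed cell has diameter at most $2$ in $K'$, and its image under $\pi$ has $d_p$-diameter at most $6\delta$. By Lemma~\ref{lem:complex},
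\begin{equation}\label{eq:contract}
d_p(\pi u,\pi u')\leq12\delta\,(d(u,u')+1)\qquad(u,u'\in K').
\end{equation}
Conversely, there is a universal $C$ such that
\begin{equation}\label{eq:expand}
d(u,u')\leq C\,(d_p(\pi u,\pi u')+1)\qquad(u,u'\in K').
\end{equation}
Indeed, each line of the cylinder passes through two cells, so $d(u,\pi u)\leq4$. Through the cylinder over $Z_2$, each $x\in M$ is within distance $10$ in $K'$ of a vertex $v\in M$ of $Z_2$ with $d_p(x,v)\leq\delta$. Through the cylinder over $Z_3$, two such vertices with $d_p(v,v')\leq3\delta$ are within distance $10$. So points of $M$ at $d_p$-distance at most $\delta$ are within distance $30$ in $K'$. Finally, as the image of $p$ is $\eta$-dense, any $x,y\in M$ are joined by a chain of at most $2d_p(x,y)/\delta+2$ such steps. This proves \eqref{eq:expand}.

\subsection{Spreading the manifold over the cylinder}

The next lemma is where the assumption $n\geq5$ is needed.

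\begin{lemma}\label{lem:spread}
There is a $UV^1(\eta)$ map $p'\colon M\to K'$ such that $\pi p'$ is properly homotopic to the identity through a homotopy whose tracks have $d_p$-diameter at most $\delta$.
\end{lemma}

\begin{proof}
Subdivide $Z$ so finely that all sets $\sigma\times\{s\}$, with $\sigma$ a simplex of the subdivision and $s\in[0,1]$, have diameter less than $\eta/10$ in $K'$. Let $L$ be the $2$-skeleton of this subdivision, and let $N\subseteq K'$ be the mapping cylinder of $e|_L$. Throughout the proof, $D=D^i$ with $i\leq2$.

\emph{Step 1: pushing discs into $N$.} A map $\alpha\colon D\to K'$ with $\alpha(\partial D)\subseteq N$ can be replaced by a map into $N$ with the same boundary values, moving no point by more than $\eta/5$. To see this, partition $[0,1]$ so finely that the cells $\sigma\times[s_k,s_{k+1}]$ meeting $\alpha(D)$ have diameter less than $\eta/5$. The cells outside $N$ have dimension at least $3$. We can push $\alpha$ off them, starting in the top dimension, and every point remains in a closed cell which originally contained it.

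\emph{Step 2: embedding $L$.} Since $n\geq5$, we can approximate $e|_L$ by a closed piecewise linear embedding $\iota\colon L\to M$. Its mapping cylinder is
\[
N_\iota=M\times\{1\}\cup\iota(L)\times[0,1]\subseteq M\times[0,1].
\]
Take a small continuous function $\lambda\colon L\to(0,\frac12)$ and define $\varphi\colon N_\iota\to N$ as follows. It is the identity on $M$, it maps $\iota(l)\times[0,1-\lambda(l)]$ linearly onto $l\times[0,1]$, and it maps the rest of that interval onto the Euclidean segment from $e(l)$ to $\iota(l)$. Define $\psi\colon N\to N_\iota$ by exchanging the roles of $e$ and $\iota$.

If $\lambda$ and $|\iota-e|$ are small enough, then $\varphi\psi$ is within $\eta/5$ of the identity. Moreover, $\psi\varphi$ is then homotopic to the identity through a homotopy whose tracks have $\varphi$-images of diameter less than $\eta/5$.

\emph{Step 3: the map.} Choose a triangulation of $M$ which contains $\iota(L)$ as a full subcomplex and whose simplices have diameter less than $\eta/5$ in $K'$. Write each point of $M$ as $x=(1-s)a+sb$ in its simplex, where $a\in\iota(L)$ and $b$ lies in the face having no vertex in $\iota(L)$. The coordinate $s=s(x)$ is continuous and vanishes exactly on $\iota(L)$. Put
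\[
\rho(x)=\begin{cases}a,&s\leq\frac12,\\(2-2s)a+(2s-1)b,&s\geq\frac12,\end{cases}
\qquad h(x)=\min(2s,1).
\]
Then $f=(\rho,h)$ maps $M$ to $N_\iota$, and we define $p'=\varphi f$.

If $\iota$ is close enough to $e|_L$ and the triangulation is fine enough, then $\pi p'$ is as close to the identity as we please. The Euclidean straight line homotopy then has the required properties, and $p'$ is proper.

\emph{Step 4: lifting discs.} Let $\alpha_0\colon\partial D\to M$, and let $\alpha\colon D\to K'$ extend $p'\alpha_0$. Apply Step 1, compose with $\psi$, and correct the boundary values on a collar by the homotopy from Step 2. We obtain an extension $(\gamma,\kappa)\colon D\to N_\iota$ of $f\alpha_0$ whose $\varphi$-image lies within $2\eta/5$ of $\alpha(D)$.

Attach one more collar to $D$. On it, let $\gamma$ be the linear homotopy from $\rho\alpha_0$ to $\alpha_0$, and let $\kappa$ be constant along the collar lines. On the boundary of the enlarged disc we now have $\gamma=\alpha_0$ and $\kappa=h\alpha_0$. The map $(\rho\gamma,\kappa)$ takes values in $N_\iota$. It differs from the previous map only by a reparametrization and by moves within single simplices of $M\times\{1\}$.

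In the interior of the enlarged disc, $\gamma$ maps the closure of $\{\kappa<1\}$ into the open set $\{s<\frac12\}$. Since $2+2<n$, we can perturb $\gamma$ in the interior so that it misses $\iota(L)$ there. We take the perturbation so small that it tends to zero at the boundary, preserves the open condition just mentioned, and changes $\varphi(\rho\gamma,\kappa)$ by less than $\eta/5$.

Writing $\gamma=(1-s)a+sb$, define
\[
\tilde\alpha=\begin{cases}(1-\frac\kappa2)a+\frac\kappa2b,&s<\frac12,\\ \gamma,&s\geq\frac12.\end{cases}
\]
This map is continuous. Indeed, $\kappa=1$ wherever $s\geq\frac12$, and $s=0$ occurs only at boundary points, where also $\kappa=0$. It extends $\alpha_0$ and satisfies $f\tilde\alpha=(\rho\gamma,\kappa)$. Hence $p'\tilde\alpha(D)$ lies within $4\eta/5$ of $\alpha(D)$.
\end{proof}

\subsection{The new cycle}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
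Let $p'$ be given by Lemma~\ref{lem:spread}. Since $d_p(x,\pi p'x)\leq\delta$, the first claim follows from \eqref{eq:contract} and \eqref{eq:expand}. In particular $d_{p'}\leq1$ implies $d_p\leq1$, so $p'$ is admissible.

For the second claim, let $X\subseteq M$ have $d_{p'}$-diameter at most $\frac12$, and let $x\in X$. By Lemma~\ref{lem:complex}, $p'|_X$ is null-homotopic in $B(p'x,2)$. By \eqref{eq:contract}, $\pi p'|_X$ is therefore null-homotopic within $d_p$-distance $37\delta$ of $x$. It is homotopic to the inclusion of $X$ through tracks of $d_p$-diameter at most $\delta$. This proves the second claim.

For the third claim, let $C_*$ be the subcomplex of singular chains generated by the simplices of $c$ and their faces. Three barycentric subdivisions give a chain map $S$ from $C_*$ to the simplicial chains of $Z_1\times\{0\}\subseteq K'$. Each $S\sigma$ is a sum of a universally bounded number of simplices. The locally finite cycle $Sc$ is mapped to $[M]$ by $\pi_*$. As $\pi$ is a proper homotopy equivalence and $\pi p'$ is properly homotopic to the identity, $Sc$ represents $p'_*[M]$. Proposition~\ref{prop:lift}, applied to $p'$, gives a $p'$-small fundamental cycle
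\[
c'=ESc+\partial\beta,\qquad\norm\beta_W<\norm c_W ,
\]
where $\beta$ is $p'$-small.

We compare $ES$ with the inclusion of $C_*$ at the old scale. Mark $\sigma$ by the image $u_\sigma\in K$ of its first vertex. Let $x$ be a point of a simplex of $ES\sigma$. Then $p'x$ is within distance $\delta$ of a point $u$ in the cell of $Z_1\times\{0\}$ belonging to $\sigma$. By \eqref{eq:contract} we have $d_p(x,\pi u)\leq25\delta$, and $p\pi u$ is within $2\delta$ of $u_\sigma$. Thus $\sigma$ and $ES\sigma$ both lie in $V_p(u_\sigma,30\delta)$, and their norms are universally bounded.

Lemma~\ref{lem:carrier}, applied to $p$ with $r=30\delta$, gives $c-ESc=\partial Hc$. Here $H\sigma$ has universally bounded norm and lies in $V_p(u_\sigma,\frac12)$. Put $b=Hc-\beta$. Then $c-c'=\partial b$, and the simplices of $b$ have $d_p$-diameter at most $1$.

Since $p$ is admissible, $ES\sigma$ and $H\sigma$ lie in $\{t\leq t(\sigma)+1\}$. Therefore $\norm{ESc}_W$ and $\norm{Hc}_W$ are at most a universal multiple of $W\norm c_W$, and the estimate follows.
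\end{proof}

\section{The metric}\label{sec:metric}

\subsection{A tower of scales}

Put $W=2C_3$. Let $K_0=[0,\infty)$, with vertices at the integers, and let $p_0=t$. Preimages of open intervals are balls or spherical shells, so they are simply connected and $p_0$ is admissible. The locally finite homology of $K_0$ vanishes. Proposition~\ref{prop:lift} with $z=0$ therefore gives a $p_0$-small fundamental cycle $c_0$ with $\norm{c_0}_W\leq1$.

Iterating Proposition~\ref{prop:step}, we obtain admissible maps $p_j\colon M\to K_j$, $p_j$-small fundamental cycles $c_j$, and chains $b_j$ with $c_j-c_{j+1}=\partial b_j$. Write $d_j=d_{p_j}$ and $V_j=V_{p_j}$. Since $C_3W=W^2/2$, we have
\begin{equation}\label{eq:norms}
\norm{c_j}_W\leq2^{-j}W^{2j},\qquad\norm{b_j}_W\leq2^{-j-1}W^{2j+2}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:scales}
d_i\leq\theta^{j-i}d_j+2\theta\quad(i\leq j),\qquad d_{j+1}\leq C_3(d_j+1),
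\end{equation}
and $d_0(x,y)=|t(x)-t(y)|$. We shall construct a metric which is comparable to $d_j$ near the shell
\[
S_j=\{2j\leq t\leq2j+2\}.
\]

\subsection{From covers to Riemannian metrics}

For a member $U$ of a cover $\cU$, let $\st(U)$ be the union of the members which meet $U$.

\begin{lemma}\label{lem:riemannian}
Let $\cU$ be a locally finite cover of $M$ by connected, relatively compact open sets. There is a complete Riemannian metric on $M$ in which every $U\in\cU$ has diameter at most $1$, and every path of length at most $1/24$ lies in some $\st(U)$.
\end{lemma}

\begin{proof}
We construct $24^2$ times the desired metric. Start with a complete metric $g_0$ so large that each set of $g_0$-diameter at most $2$ lies in a member of $\cU$. In each $U$ choose a smoothly embedded arc which passes within $g_0$-distance $1$ of every point of $U$. By general position, the arcs can be taken pairwise disjoint.

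Thicken the arcs to disjoint smooth closed balls $B_U\subseteq U$, in the shape of thin tubes with round ends. A sufficiently thin tube is almost isometric to a convex one. So we can assume that any path in $B_U$ with endpoints on $\partial B_U$ can be replaced by a path in $\partial B_U$ at most three times as long.

In a thin inner collar of $\partial B_U$ we have $g_0=ds^2+h_s$ with $h_s\geq h_0/4$. Multiply $ds^2$ by a function which is $1$ near $\partial B_U$, so that the collar gets width $2$. Extend the metric over the rest of $B_U$ so that the continued collar lines reach a centre after length at most $1$. Every point of $B_U$ is now within distance $3$ of this centre. Outside the balls we keep $g_0$.

Let $x\in U$, and take a path of $g_0$-length at most $1$ from $x$ until it first meets $B_U$. If $x$ lies in another ball, we can reach the point where the path leaves that ball at cost at most $6$. We replace the later excursions into balls by paths on their boundaries. This shows that $x$ is within $6+3+3$ of the centre of $B_U$. Hence $U$ has diameter at most $24$.

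Now consider a path of length at most $1$. If it meets some $B_U$ beyond the collar, it stays in $B_U\subseteq U$. Otherwise, projecting the collars to the boundaries turns it into a path of $g_0$-length at most $2$, which lies in some $U$. The original path then lies in $\st(U)$. It follows that bounded sets are relatively compact, so the metric is complete.
\end{proof}

For each $j\geq0$ and each vertex $v$ of $K_j$ such that $V_j(v,3)$ meets $S_j$, let $U_v$ be the component of $V_j(v,4)$ containing $V_j(v,3)$. There is such a component since $p_j$ is $UV^1(\eta)$. We call $j$ the \emph{level} of $U_v$. By \eqref{eq:scales}, $t$ varies by at most $8$ on $U_v$, and there are finitely many sets of each level. Hence these sets form a cover as in Lemma~\ref{lem:riemannian}. Let $g$ be the resulting metric and $d_g$ its distance function.

\begin{lemma}\label{lem:compare}
The metric $g$ has the following properties.
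\begin{enumerate}
\item A set of $d_j$-diameter at most $1$ which meets $\{t\leq2j+2\}$ has $d_g$-diameter at most $1$.
\item For every $R$ there is an $R'$ such that, for all $j\geq0$, $x\in S_j$ and $y\in M$,
\[
d_g(x,y)\leq R\Rightarrow d_j(x,y)\leq R',\qquad d_j(x,y)\leq R\Rightarrow d_g(x,y)\leq R' .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A set as in the first claim meets some $S_i$ with $i\leq j$, and it has $d_i$-diameter at most $1$ by \eqref{eq:scales}. It therefore lies in a set $U_v$ of level $i$.

Suppose that $d_g(x,y)\leq R$. Then $x$ and $y$ are joined by a chain of at most $72R+3$ members of the cover. As $t$ varies by at most $8$ on each member, their levels differ from $j$ by an amount bounded in terms of $R$. By \eqref{eq:scales}, so are their $d_j$-diameters.

Suppose that $d_j(x,y)\leq R$. Then $d_{j+1}(x,y)\leq R_1=C_3(R+1)$. Follow a geodesic in $K_{j+1}$ and use that the image of $p_{j+1}$ is $\eta$-dense. This gives points $x=x_0,\dots,x_k=y$ with $k\leq2R_1+1$, such that consecutive points are at $d_{j+1}$-distance at most $1$ and all points are within $d_{j+1}$-distance $R_1+1$ of $x$.

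If $\theta^{j+1}(R_1+1)\leq1$, then all these points lie in $\{t\leq2j+4\}$ by \eqref{eq:scales}. The first claim, for $j+1$, gives $d_g(x,y)\leq k$. For the finitely many other $j$, the pairs $(x,y)$ in question form a compact set.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:summable}}

\emph{Uniform contractibility.} Fix $R$ and take $R'$ from Lemma~\ref{lem:compare}. Choose $k\geq1$ with $2R'\theta^k\leq\theta$. Let $x\in S_j$ with $j>k$, and let $B$ be the $g$-ball of radius $R$ about $x$. By \eqref{eq:scales},
\begin{equation}\label{eq:ballsmall}
B\text{ has $d_i$-diameter at most }3\theta\text{ for all }i\leq j-k .
\end{equation}
By Proposition~\ref{prop:step}, $B$ is null-homotopic within $d_{j-k-1}$-distance $2$ of $x$. By \eqref{eq:scales} and Lemma~\ref{lem:compare}, this null-homotopy stays in a $g$-ball about $x$ whose radius depends only on $R$.

The $R$-balls centred in the remaining shells $S_0,\dots,S_k$ all lie in one compact set. They contract in a Euclidean ball containing that set, and this ball has finite $g$-diameter.

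\emph{Asymptotic dimension.} With $R$ and $k$ as above, consider the sets
\[
p_{j-k}^{-1}(\text{open star of }v)\cap\{2j-1<t<2j+3\},
\]
where $j>k$ and $v$ is a vertex of $K_{j-k}$. Add one relatively compact open set which contains all $R$-balls centred in $S_0,\dots,S_k$. These sets form a locally finite open cover of multiplicity at most $2n+5$. They are uniformly bounded by \eqref{eq:scales} and Lemma~\ref{lem:compare}. By \eqref{eq:ballsmall}, Lemma~\ref{lem:complex} and $3\theta<1/(n+2)$, each $R$-ball lies in one of them. Hence the asymptotic dimension is at most $2n+4$.

\emph{The cycle.} Let $P_j$ be the operator on chains which keeps the simplices with $t(\sigma)<2j$ and discards the others. In particular $P_0=0$. The faces of a kept simplex are kept, so
\[
\partial P_j=P_j\partial-P_j\partial(1-P_j).
\]
Given a compact set $A$, choose $J\geq1$ with $A\subseteq\{t\leq2J\}$ and put
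\[
\tilde c=c_J+\sum_{j=0}^{J-1}\partial P_jb_j .
\]
Using $\partial b_j=c_j-c_{j+1}$, we find
\[
\tilde c=(1-P_{J-1})c_J+\sum_{j=1}^{J-1}(P_j-P_{j-1})c_j-\sum_{j=0}^{J-1}P_j\partial(1-P_j)b_j .
\]
For every chain $\gamma$ we have $\norm{(1-P_j)\gamma}\leq W^{-2j}\norm\gamma_W$. So \eqref{eq:norms} gives
\[
\norm{\tilde c}\leq\sum_{j\geq1}2^{-j}W^2+(n+2)\sum_{j\geq0}2^{-j-1}W^2=(n+3)W^2 .
\]
Each $P_jb_j$ is an $\ell^1$-chain. Replacing these chains by sufficiently accurate finite truncations, we obtain a cycle of norm at most $\mu=(n+3)W^2+1$. It differs from $c_J$ by the boundary of a finite chain, so it is a fundamental cycle.

By the first part of Lemma~\ref{lem:compare}, all simplices of $P_jb_j$ have $d_g$-diameter at most $1$, and so do the simplices of $c_J$ which meet $A$. The theorem follows. \qed

\section{Lipschitz maps and the Higson corona}\label{sec:consequences}

In this section $M$ carries the metric $g$ constructed above.

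\subsection{Slowly varying maps}

For a map $G\colon M\to\bR^N$ let
\[
\osc(G)=\sup\{|G(x)-G(y)|:d_g(x,y)\leq1\}.
\]

\begin{lemma}\label{lem:pairing}
Let $P\subseteq\bR^N$ be a compact polyhedron or a closed submanifold, and let $y\in H^n(P;\bZ)$. There is an $\epsilon>0$ such that $\langle y,G_*[M]\rangle=0$ for every continuous $G\colon M\to P$ which is constant outside a compact set and satisfies $\osc(G)\leq\epsilon$.
\end{lemma}

\begin{proof}
Let $O$ be an open neighbourhood which retracts onto $P$, and represent the real class of $y$ by a closed $n$-form $\omega$ on $O$. Choose $\epsilon_0>0$ such that the closed $\epsilon_0$-neighbourhood of $P$ lies in $O$. Let $C$ bound $|\omega|$ on that neighbourhood.

Suppose that $\osc(G)\leq\epsilon\leq\epsilon_0$ and that $G$ is constant outside the compact set $A$. Take the cycle $\sum a_\sigma\sigma$ which Theorem~\ref{thm:summable} provides for $A$. Let $\bar\sigma$ be the affine simplex spanned by the images under $G$ of the vertices of $\sigma$. The linear homotopies from $G\sigma$ to $\bar\sigma$ stay in $O$ and are compatible with faces. They are constant for simplices which do not meet $A$. Hence
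\[
|\langle y,G_*[M]\rangle|=\Bigl|\sum a_\sigma\int_{\bar\sigma}\omega\Bigr|\leq\mu C\epsilon^n .
\]
The left hand side is an integer, so it vanishes when $\mu C\epsilon^n<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:pairing} to $P=S^n$. If there were a proper Lipschitz map $M\to\bR^n$ of non-zero degree, we could compose it with a contraction of $\bR^n$ and a Lipschitz collapse $\bR^n\to S^n$ of degree one. This would show that $M$ is hyperspherical.
\end{proof}

\subsection{The boundary maps}

The Higson compactification $hM$ is the spectrum of the algebra of bounded continuous functions whose variation on unit balls tends to zero at infinity. The corona is $\nu M=hM\setminus M$.

\begin{proof}[Proof of Theorem~\ref{thm:corona}]
Since $\nu M$ is compact, it suffices for the first map to consider integral \v Cech classes. Such a class has the form $F^*y$, where $F\colon\nu M\to P$ is a map to a compact polyhedron $P\subseteq\bR^N$ and $y\in H^{n-1}(P;\bZ)$. As $P$ is a neighbourhood retract, $F$ extends to a neighbourhood of $\nu M$ in $hM$. The variation of the extension on unit balls tends to zero at infinity.

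For large $J$, let $\chi\colon M\to[0,1]$ be the piecewise linear function of $t$ which is $0$ for $t\leq J$, is $1$ for $t\geq2J$, and is linear in between. Define a map to the unreduced suspension of $P$ by
\[
G=\bigl((1-|2\chi-1|)F,\ \chi\bigr)\colon M\to\Sigma P\subseteq\bR^{N+1}.
\]
It is constant outside a compact set. The pair $(F,\chi)$ also defines a map from $(hM,\nu M)$ to the cone on $P$ relative to its base. By naturality of the boundary map, the image of $F^*y$ in $H^n_c(M)$ is, up to sign, the pullback by $G$ of the suspension of $y$.

By Lemma~\ref{lem:compare} and \eqref{eq:scales}, the variation of $t$ on unit balls is bounded. Hence $\osc(G)\to0$ as $J\to\infty$, and Lemma~\ref{lem:pairing} shows that the image of $F^*y$ is zero.

The Chern character commutes with boundary maps, and it is injective on $K^n(\bR^n)$. So the boundary map $\partial^*$ in $K$-theory is zero as well. It follows that
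\[
\langle\partial[\Dirac],x\rangle=\pm\langle[\Dirac],\partial^*x\rangle=0
\]
for all $x\in K^{n-1}(\nu M)$.

It remains to show that $\Dirac$ is not Fredholm. Let $N_k$ be the nerves of a sequence of uniformly bounded covers of finite multiplicity whose Lebesgue numbers increase sufficiently fast. Such covers were constructed in Section~\ref{sec:metric}. Yu's theorem \cite{Yu} states that, for a proper metric space of finite asymptotic dimension, the assembly map
\[
\varinjlim K_*(N_k)\to K_*(C^*(M))
\]
from locally finite $K$-homology to the $K$-theory of the Roe algebra is an isomorphism.

By uniform contractibility and induction over skeleta, there is a proper map $N_k\to M$ whose composition with the canonical map $M\to N_k$ is at bounded distance from the identity. The same induction shows that this composition is properly homotopic to the identity. Thus $K_n(M)\cong\bZ$ injects into the direct limit, and the coarse index of its generator $[\Dirac]$ is non-zero.

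If $\Dirac$ were Fredholm, its coarse index would come from the $K$-theory of the ideal of compact operators in $C^*(M)$. The map induced by the inclusion of this ideal is zero. Indeed, it factors through the $K$-theory of the Roe algebra of a geodesic ray in $M$, which vanishes \cite{Roe96}. This is a contradiction.
\end{proof}

\end{document}
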